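# The Dirichlet problem for $K_\eta$ and for every $\sigma_k$ in Minkowski space on arbitrary domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guo and Jiao solved the Dirichlet problem for spacelike graphs of prescribed $(\eta,n)$-curvature over convex admissible domains, assuming a subsolution. We remove both conditions on the domain. We also prove the same theorem for the curvature $\sigma_k$, for all $2\le k\le n$. The curvature estimate combines a Jacobi inequality at almost convex points with a Liouville theorem for blow-up limits.

## 1. Results

Let $\Omega\subset\mathbb R^n$ be a bounded domain with smooth boundary. A function $u\in C^2(\overline\Omega)$ is *spacelike* if $|Du|<1$ on $\overline\Omega$. Put $v=(1-|Du|^2)^{-1/2}$. The principal curvatures $\kappa_1\ge\dots\ge\kappa_n$ of its graph in $\mathbb R^{n,1}$ are the eigenvalues of $h=vD^2u$ with respect to $g=I-Du\otimes Du$. Write $H=\sum\kappa_i$ and $\lambda_i=H-\kappa_i$. We treat two cases together:

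- **Case $(\eta)$:** $n\ge3$, $P=K_\eta=\lambda_1\cdots\lambda_n$, and $\Gamma=\{\lambda_i>0\text{ for all }i\}$. In this case we set $k=2$.
- **Case $(\sigma)$:** $2\le k\le n$, $P=\sigma_k$, and $\Gamma=\Gamma_k=\{\sigma_1,\dots,\sigma_k>0\}$.

For $n=2$ one has $K_\eta=\sigma_2$. A spacelike $u$ is *admissible* if $\kappa[u]\in\Gamma$ on $\overline\Omega$.

**Theorem 1.** *Let $\Omega$ be any bounded smooth domain and $\varphi\in C^\infty(\overline\Omega)$. Let $\psi\in C^\infty(\overline\Omega\times\mathbb R)$ satisfy $\psi>0$ and $\psi_z\ge0$. In either case, the problem*
$$P(\kappa[u])=\psi(x,u)\ \text{ in }\Omega,\qquad u=\varphi\ \text{ on }\partial\Omega$$
*has an admissible solution $u\in C^\infty(\overline\Omega)$ if and only if there is an admissible $\underline u\in C^2(\overline\Omega)$ with $P(\kappa[\underline u])\ge\psi(x,\underline u)$ in $\Omega$ and $\underline u=\varphi$ on $\partial\Omega$. The admissible solution is unique.*

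For example, the theorem applies on every $\Omega$, of any topology, with $\varphi=\sqrt{1+|x|^2}$ and $0<\psi(x)\le P(1,\dots,1)$.

The second-order estimates allow gradient dependence. Put $f=P^{1/\deg P}$ and consider
$$f(\kappa[u])=\psi(x,u,Du),\qquad |u|+v\le A,\quad \psi\ge 1/A,\quad \|\psi\|_{C^2}\le A. \tag{1}$$
The bounds on $\psi$ are needed only at arguments allowed by $|u|+v\le A$.

**Theorem 2.** *Let $u\in C^4(\Omega)\cap C^2(\overline\Omega)$ be admissible and satisfy (1).*

*(a) $\max_{\overline\Omega}|D^2u|\le C(1+\max_{\partial\Omega}|D^2u|)$, with $C=C(n,\Omega,A)$.*

*(b) Suppose $\underline u$ is admissible, $\underline u\le u$ in $\Omega$, and $\underline u=u=\varphi$ on $\partial\Omega$. Then $\max_{\partial\Omega}|D^2u|\le C$. Here $C$ depends only on $n,\Omega,A,\|\varphi\|_{C^4}$ and a compact set of admissible pairs containing the values of $(D^2\underline u,D\underline u)$.*

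The proof of (a) also gives a Euclidean result.

**Theorem 3.** *Let $2\le k\le n$. Let $M\subset\mathbb R^{n+1}$ be a smooth closed star-shaped hypersurface with $|X|\le A$, $\langle X,\nu\rangle\ge1/A$ and $\kappa\in\Gamma_k$. Suppose $\sigma_k^{1/k}(\kappa)=\psi(X,\nu)$, where $\psi\ge1/A$ and $\|\psi\|_{C^2}\le A$. Then $|\kappa|\le C(n,A)$.*

The constants come from compactness arguments and are not explicit.

### Previous results and what is new

Guo and H. Jiao [GJ1] proved Theorem 1 for $K_\eta$ when $\Omega$ is convex and admissible. The latter condition amounts to strict mean convexity of $\partial\Omega$. Guo and Y. Jiao [GJ2] treated related quotient operators of order less than $n$, which do not include $K_\eta$.

For $\sigma_k$ in Minkowski space, existence results were known for:

- $k=1$ [BS] and $k=n$ [D, G];
- $k=2$ on convex domains [Ba, U, W];
- $k=n-1$ and $k=n-2$ [RW].

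The range $3\le k\le n-3$ is stated as open in [GJ1]. B. Wang [W] proved the global estimate under an additional semiconvexity assumption. As explained in [W], Bayard's boundary estimate requires constant boundary data when $k\ge3$.

Theorem 3 answers a question of Guan, Li and Li [GLL]. After [GRW, RW], the best results I know are those of Yan [Y1], for $2k\ge n$, and Yang [Y2], for $2k>n$. Both rest on pointwise concavity inequalities for the largest curvature.

To my knowledge, the following are new:

1. Theorems 1 and 2(b) need no geometric condition on $\Omega$ and allow general boundary data. This was known for $k=n$ [G].
2. The curvature estimates and the existence theorem hold for every $k$, including $3\le k<n/2$, with no convexity assumption beyond admissibility.

Several ideas are borrowed. Lemma 6 is in the spirit of the Jacobi inequality for $\sigma_2$ in [SY]. Blow-up followed by a Liouville theorem was used for gradient estimates in [DK]. Step 2 of Section 4 is modelled on Bony's propagation of maxima [Bo]. Section 5 uses Ivochkina's auxiliary function [I], Guan's distance barrier [G], and Trudinger's argument for the double normal derivative [T].

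## 2. Preliminaries

Subscripts on $f$ and $P$ denote partial derivatives, and $(\mu|i)$ is $\mu$ with its $i$th entry deleted. We use Newton's inequalities and the following standard facts (see [CNS, HS]), with $\Gamma_0$ the whole space.

- If $\mu\in\Gamma_j$, then $(\mu|i)\in\Gamma_{j-1}$.
- On $\Gamma_j$, the functions $\sigma_j^{1/j}$ and $\sigma_{j+1}/\sigma_j$ are concave and nondecreasing in each variable.
- A real vector with $\sigma_j=\sigma_{j+1}=0$ has at most $j-1$ nonzero entries.

We also use the identity
$$\sum_i\mu_i^2\,\partial_i\sigma_j=\sigma_1\sigma_j-(j+1)\sigma_{j+1}. \tag{2}$$

**Lemma 4.** *Let $j\ge1$, and let $\mu\in\overline\Gamma_j$ have at least $j$ nonzero entries.*

*(i) $\sigma_{j-1}(\mu|i)>0$ for all $i$. In particular $\mu\in\Gamma_{j-1}$.*

*(ii) If $\sigma_j(\mu)=0$, then $\sigma_{j+1}(\mu)<0$.*

*(iii) If $j\ge2$, the Hessian of $q=\sigma_j/\sigma_{j-1}$ at $\mu$ has kernel $\mathbb R\mu$.*

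*Proof.* (i) This is clear if $j=1$ or $\sigma_j(\mu)>0$. If $\sigma_j(\mu)=\sigma_{j-1}(\mu|i)=0$, then also $\sigma_j(\mu|i)=0$. So $\mu$ has at most $j-1$ nonzero entries, a contradiction.

(ii) Newton's inequality gives $\sigma_{j+1}\le0$, and the third fact above excludes equality.

(iii) By (2), $jq=\sum_i(\mu_i-\mu_i^2/w_i)$, where
$$w_i=\frac{\sigma_{j-1}(\mu)}{\sigma_{j-2}(\mu|i)}=\mu_i+\frac{\sigma_{j-1}(\mu|i)}{\sigma_{j-2}(\mu|i)}$$
is positive and concave. Differentiating twice in a direction $\zeta$ gives
$$-jq''=\sum_i\Big[\frac2{w_i}\Big(\zeta_i-\mu_i\frac{w_i'}{w_i}\Big)^2-\frac{\mu_i^2}{w_i^2}w_i''\Big].$$
If $q''=0$, every term vanishes. For $j=2$ all $w_i$ equal $\sigma_1$, so $\zeta\in\mathbb R\mu$.

For $j>2$, assume $\mu_1\ne0$. Then $w_1''=0$, and induction gives $(\zeta|1)=t(\mu|1)$. By homogeneity $\mu$ lies in the kernel, so after subtracting $t\mu$ we may assume $(\zeta|1)=0$. Then $\zeta_1(1-\mu_1/w_1)=0$. Since $w_1>\mu_1$, we get $\zeta_1=0$. ∎

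In both cases $f$ is concave and homogeneous of degree one, $f_i>0$ in $\Gamma$, and $f=0$ on $\partial\Gamma$. The associated function $F$ of symmetric matrices is concave. On $\Gamma$ we have $0<\lambda_i\le nH$ and $|\kappa|\le CH$, and also $\kappa_k+\dots+\kappa_n>0$. A nonnegative vector with at least $k$ positive entries lies in $\Gamma$. Put
$$\mathcal T=\sum f_i\ge f(1,\dots,1)\ge1,\qquad \mathcal S=\sum f_i\kappa_i^2 .$$

**Lemma 5.** *On $\Gamma$ the following hold.*

*(a) If $\kappa_i\le0$, then $f_i\ge c\mathcal T$.*

*(b) $\mathcal S\ge cfH$.*

*(c) If $\kappa_n\le-\beta H$ with $\beta>0$, then $f_i\kappa_i^2\ge c_\beta\mathcal TH^2$ for at least $k$ indices $i$.*

*(d) For each $r$, $\ f_r|\kappa_r|\le Cf+C\big(f_r\sum_{i\ne r}f_i\kappa_i^2\big)^{1/2}$.*

*Proof.* **Case $(\sigma)$.** For (a), use $P_i=\sigma_{k-1}-\kappa_i\sigma_{k-2}(\kappa|i)\ge\sigma_{k-1}$ and $\sum P_i=(n-k+1)\sigma_{k-1}$. Part (b) follows from (2) and the Newton–Maclaurin inequality $(k+1)\sigma_{k+1}\le\frac{n-k}n\sigma_1\sigma_k$.

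For (c), a vector in $\overline\Gamma_k$ with a negative entry has more than $k$ nonzero entries. Otherwise all its elementary symmetric functions, and hence all its entries, would be nonnegative. By Lemma 4(i), all $P_i$ are positive at such a vector. Now use compactness of $\{\kappa\in\overline\Gamma_k:H=1,\ \kappa_n\le-\beta\}$.

Part (d) is trivial for $k=n$. For $k<n$, put $s_j=\sigma_j(\kappa|r)$ and $q=s_k/s_{k-1}$, so that $P=P_r(\kappa_r+q)$. Then $P_i\ge P_rq_i$ for $i\ne r$. By (2) and Newton's inequality,
$$\sum_{i\ne r}q_i\kappa_i^2=kq^2-(k+1)\frac{s_{k+1}}{s_{k-1}}\ge\frac k{n-k}q^2 .$$
So $P_rq^2\le C\sum_{i\ne r}P_i\kappa_i^2$. Together with $P_r|\kappa_r|\le P+P_r|q|$, this gives (d).

**Case $(\eta)$.** Here $f_i=\frac fn\sum_{j\ne i}\lambda_j^{-1}$ and $\lambda_1$ is the smallest $\lambda_j$. Hence $f_i\ge c\mathcal T$ for $i\ge2$, and $f_1\ge cf/H$. This gives (a) and (b). It also gives (c), with the indices $2$ and $n$, because $\lambda_1>0$ forces $\kappa_2\ge|\kappa_n|/(n-2)$.

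For (d), let $m=\max\{|\kappa_i|:i\ge2,\ i\ne r\}$. If $|\kappa_r|\le2nm$, then $f_r\kappa_r^2\le C\sum_{i\ne r}f_i\kappa_i^2$. Otherwise $\kappa_r>0$ and $\lambda_i\ge\kappa_r/2$ for all $i\ne r$, so $f_r\kappa_r\le2f$. ∎

**Identities on the graph.** Let $X=(x,u)$, $E=(0,\dots,0,1)$ and $\nu=v(Du,1)$, so that $v=-\langle\nu,E\rangle$. We compute in an orthonormal frame $e_i$ that diagonalizes $h$ at the point considered. Put $L_0=F^{ij}\nabla_{ij}$ and $|\nabla\phi|_F^2=\sum f_i(\nabla_i\phi)^2$.

For a constant vector $Z$, the Gauss, Weingarten and Codazzi equations give
$$\nabla_{ij}X=h_{ij}\nu,\qquad\nabla_i\langle\nu,Z\rangle=\kappa_i\langle e_i,Z\rangle,\qquad L_0\langle\nu,Z\rangle=\mathcal S\langle\nu,Z\rangle+\langle\nabla\psi,Z\rangle. \tag{3}$$
The commutation formula (see [U, GJ1]) gives
$$L_0h_{aa}=-F''(\nabla_ah,\nabla_ah)+\mathcal S\kappa_a-\psi\kappa_a^2+\nabla_{aa}\psi.$$
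Regard $\psi$ as a function of $(X,\nu)$. Put $b_i=d_\nu\psi(e_i)$ and $L=L_0-\sum b_i\nabla_i$. By the chain rule and the Codazzi equation,
$$\begin{aligned}L\langle\nu,Z\rangle&=\mathcal S\langle\nu,Z\rangle+O\big(\|\psi\|_{C^1}|Z|\big),\\ Lh_{aa}&=-F''(\nabla_ah,\nabla_ah)+\mathcal S\kappa_a+O\big(\|\psi\|_{C^2}(1+H^2)\big).\end{aligned}\tag{4}$$
The implied constants depend only on $n$ and the bound for $v$.

## 3. A Jacobi inequality at almost convex points

**Lemma 6.** *For every $\varepsilon\in(0,1)$ there is $\delta>0$ with the following property. Let $h=\operatorname{diag}\kappa$ with $\kappa\in\Gamma$ and $\kappa_k\le\delta H$. Let $T_{ija}$ be a symmetric 3-tensor, and put $T_a=(T_{ija})_{ij}$. Then*
$$-\sum_a(\log F)''(T_a,T_a)\ge\frac{1-\varepsilon}H\sum_a\frac{f_a}f(\operatorname{tr}T_a)^2 .$$

*Proof.* We may replace $f$ by $P$. On the left, the terms with three distinct indices are nonnegative, and we discard them. We group the remaining terms by the vectors $\xi=(T_{iia})_{i=1}^n$, and prove one inequality for each $a$.

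It suffices to fix $a$, take any sequence with $\kappa_k/H\to0$, and prove that inequality for all $\xi$ along a subsequence.

**Case $(\eta)$.** Normalize $H=1$. Then $\lambda_1\to0$ and $\lambda_i\to1$ for $i\ge2$. With $\tau=\sum\xi_i$, we need
$$\sum_i\frac{(\tau-\xi_i)^2}{\lambda_i^2}+2\sum_{i\ne a}\frac{\xi_i^2}{\lambda_i\lambda_a}\ge(1-\varepsilon)\,\tau^2\sum_{i\ne a}\frac1{\lambda_i}.$$
If $a=1$, the first sum is at least $(n-1)^2\tau^2/\sum\lambda_i^2=(n-1+o(1))\tau^2$. If $a>1$, the two terms with $i=1$ add up to at least $\tau^2/(\lambda_1^2+\lambda_1\lambda_a/2)=(2+o(1))\tau^2/\lambda_1$. Both bounds suffice.

**Case $(\sigma)$.** Let primes denote derivatives along $\kappa+t\xi$ at $t=0$. Put $m=P_a$ and $m_i=\sigma_{k-2}(\kappa|ia)>0$ for $i\ne a$. We need
$$\mathcal Q:=\frac1m\Big(\frac{P'^2}P-P''\Big)+2\mathcal E\ge(1-\varepsilon)\frac{(\sum\xi_i)^2}H,\qquad \mathcal E:=\sum_{i\ne a}\frac{m_i}m\xi_i^2. \tag{5}$$

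Normalize $\kappa_k=1$, so that $H\to\infty$. After passing to a subsequence, $\kappa_1,\dots,\kappa_l\to\infty$ and $(\kappa_{l+1},\dots,\kappa_n)\to\mu$, for some $1\le l\le k-1$. Put $j=k-l$. Then $\mu\in\overline\Gamma_j$ has at least $j$ positive entries, so Lemma 4 applies to it.

*Suppose first that $a>l$.* By Lemma 4(i), $m/(\kappa_1\cdots\kappa_l)$ has a positive limit. Hence $P/m$ and all $P_i/m$ are bounded. Since $m-P_i=(\kappa_i-\kappa_a)m_i$, we have
$$\sum\xi_i=\frac{P'}m+\sum_{i\ne a}(\kappa_i-\kappa_a)\frac{m_i}m\xi_i,$$
$$\sum_{i\ne a}(\kappa_i-\kappa_a)^2\frac{m_i}m=H-n\kappa_a-\frac{kP}m+\kappa_a\sum_i\frac{P_i}m=H+O(1).$$
Concavity of $P^{1/k}$ gives $P'^2/P-P''\ge P'^2/(kP)$. By Cauchy–Schwarz, $(\sum\xi_i)^2\le(H/2+O(1))\mathcal Q$. This proves (5).

*Now suppose that $a\le l$.* Put $s_r=\sigma_r(\kappa|a)$ and
$$q=\frac{s_{k-1}}{s_{k-2}}>0,\qquad D=-\frac{s_k}{s_{k-2}},\qquad y=\frac Dq=-\frac{s_k}{s_{k-1}},\qquad z=\frac Pm=\kappa_a-y>0 .$$
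The functions $q$ and $\log m$ are concave, and $y$ is convex. Since $\log P=\log m+\log z$,
$$\mathcal Q\ge z'^2/z+y''+2\mathcal E. \tag{6}$$
We also have
$$\frac m{m_i}=\kappa_i+\frac{\sigma_{k-1}(\kappa|ia)}{\sigma_{k-2}(\kappa|ia)}\le\kappa_i+C. \tag{7}$$
Indeed, raising the bounded entries to a fixed positive constant does not decrease the quotient. At most $k-2$ entries are unbounded, so every monomial in the numerator then has a bounded factor.

By (7), $(\sum_{i\ne a}\xi_i)^2\le(H-\kappa_a+C)\mathcal E$. In view of (6) and Cauchy–Schwarz, (5) follows once we prove
$$z'^2/z+y''+(1+\tfrac\varepsilon2)\mathcal E\ge(1-o(1))\,\xi_a^2/\kappa_a. \tag{8}$$

Let $I=\{1,\dots,l\}\setminus\{a\}$. For $i\in I$ put $\varrho_i=1/\kappa_i$ and $x_i=\xi_i/\kappa_i$. Put $\zeta=(\xi_i)_{i>l}$ and $\|\xi\|^2=|x|^2+|\zeta|^2$. By (7), $\|\xi\|^2\le C\mathcal E$. We have
$$s_r\prod_{i\in I}\varrho_i=\sum_{t\ge0}\sigma_t(\varrho)\,\sigma_{r-l+1+t}(\kappa_{l+1},\dots,\kappa_n). \tag{9}$$
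So $q$ and $D$ are smooth functions of $(\varrho,\kappa_{l+1},\dots,\kappa_n)$ near $(0,\mu)$. At $\varrho=0$ they reduce to
$$\bar q=\sigma_j/\sigma_{j-1},\qquad \bar D=-\sigma_{j+1}/\sigma_{j-1}.$$
Note that $\varrho_i'=-\varrho_ix_i$ and $\varrho_i''=2\varrho_ix_i^2$. Hence, for $\|\xi\|\le1$, the first two derivatives of $q$ and $D$ differ by $o(1)$ from those of $\bar q$ and $\bar D$ at $\mu$ in the direction $\zeta$.

If $\sigma_j(\mu)>0$, then $y=O(1)$ and $y'^2\le C\mathcal E$. Thus $\xi_a^2=(z'+y')^2\le(\kappa_a+C)(z'^2/z+\mathcal E)$, which gives (8).

If $\sigma_j(\mu)=0$, then $q\to0$, and $D\to\bar D(\mu)>0$ by Lemma 4(ii). So $y>0$, and
$$\frac{z'^2}z+y''=\frac{z'^2}z+\frac{y'^2}y+y(\log y)''\ge\frac{\xi_a^2}{\kappa_a}+y(\log y)''.$$
Also $m_i/m\ge q_i/q$, because $m=qs_{k-2}$. Multiplying by $q$, we see that (8) holds if eventually, for all $\xi$,
$$J:=D''-\frac{D'^2}D+D\Big(\frac{q'^2}{q^2}-\frac{q''}q\Big)+(1+\tfrac\varepsilon2)\sum_{i\ne a}q_i\xi_i^2\ge0.$$

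Suppose instead that $J<0$ along a subsequence, with $\|\xi\|=1$ and $(x,\zeta)$ convergent. Since $q''\le0$ and $q\to0$, the limit direction satisfies $\bar q'=\bar q''=0$. For $i\in I$, (9) gives $\kappa_i^2q_i=-\partial q/\partial\varrho_i\to\bar D(\mu)$. Therefore, at $\mu$,
$$\bar D''-\frac{\bar D'^2}{\bar D}+(1+\tfrac\varepsilon2)\Big(\sum\bar q_i\zeta_i^2+\bar D|x|^2\Big)\le0 .$$
The last bracket is positive, because $\bar q_i=\sigma_{j-1}(\mu|i)/\sigma_{j-1}(\mu)>0$. So we reach a contradiction if
$$\bar J:=\bar D''-\bar D'^2/\bar D+\sum\bar q_i\zeta_i^2\ge0.$$

- If $j=1$, then $\sum\mu_i=\sum\zeta_i=0$, and $\bar J=2|\zeta|^2-2(\mu\cdot\zeta)^2/|\mu|^2\ge0$.
- If $j\ge2$, then $\zeta=t\mu$ by Lemma 4(iii). Homogeneity and (2) give $\bar J=(-2+(j+1))\,t^2\bar D\ge0$. ∎

## 4. Proof of Theorem 2(a)

### Step 1. The maximum point is not almost convex

Let $Q=\log H+Nv$. Suppose $Q$ has an interior maximum at which $H\ge1$ and $\kappa_k\le\delta H$, where $\delta=\delta(\varepsilon)$ comes from Lemma 6. We have $-F''=-F(\log F)''-F'^2/F$ and $|\nabla\psi|\le CH$. So (4) and Lemma 6 give
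$$0\ge LQ\ge-\varepsilon|\nabla\log H|_F^2+(1+N)\mathcal S-C_0(H+N).$$
At this point $|\nabla\log H|_F^2=N^2|\nabla v|_F^2\le N^2A^2\mathcal S$. By Lemma 5(b) we can fix $N$ so that $N\mathcal S\ge(C_0+1)H$. Then fix $\varepsilon=(2NA)^{-2}$, which fixes $\delta$. We conclude that $H\le C_0N$ at such a maximum.

Suppose Theorem 2(a) fails. Then there are solutions $u_j$ of (1), with right sides $\psi_j$, such that
$$\max_{\overline\Omega}H\big/\big(1+\max_{\partial\Omega}H\big)\to\infty.$$
Let $x_j$ maximize $Q$, and put $M_j=H(x_j)\ge e^{-NA}\max H$. For large $j$, the point $x_j$ is interior and $\kappa_k(x_j)>\delta M_j$. Rescale:
$$U_j(y)=M_j\big(u_j(x_j+y/M_j)-u_j(x_j)\big),\qquad y\in\Omega_j=M_j(\Omega-x_j).$$
Then $|D^2U_j|\le C$, and $D^2U_j\to0$ uniformly on $\partial\Omega_j$.

Along a subsequence, $\Omega_j$ converges to a set $\Omega_\infty$ that is $\mathbb R^n$ or a half-space, and $U_j\to U$ in $C^1$ on bounded sets, up to the boundary. In the half-space case $DU$ equals a constant $p_0$ on $\partial\Omega_\infty$.

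The rescaled right sides tend to zero in $C^2$. So for $U_j$, and for any fixed dilation of $U_j$, the right side, the drift $b$ and the error terms in (4) are all $o(1)$.

### Step 2. A Liouville theorem

We show that **$DU$ takes values in an affine subspace of dimension at most $k-1$.**

Fix a unit vector $e\in\mathbb R^n$. Put $a=\sup\partial_eU$ and $Z=(e,a)$. In the half-space case, assume $a>p_0\cdot e$. Below, $|\cdot|$ on $\mathbb R^{n+1}$ is the Euclidean norm.

*Claim. For every $\ell\ge1$ there is $y_0\in\Omega_\infty$ such that, for every $R\ge1$, some $y\in\overline\Omega_\infty$ and $t\in[\frac12,3]$ satisfy*
$$\big|R^{-1}\big(y-y_0,\,U(y)-U(y_0)\big)-tZ\big|^2\le2/\ell. \tag{10}$$

For $Y=(Y',Y_{n+1})\in\mathbb R^{n+1}$ put
$$t=e\cdot Y',\qquad\rho(Y)=(t-1)^2+\ell\,|Y-tZ|^2.$$
Then $\rho(0)=1$ and $\partial_Z\rho=2(t-1)$. We will choose $B$ large and then $\tau>0$ small, both independently of $R$ and $j$. Pick $y_0$ with $\partial_eU(y_0)>a-\tau$.

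Translate $(y_0,U_j(y_0))$ to the origin and shrink the graph of $U_j$ by the factor $R$. On the compact part $\{\rho\le2\}$ of the resulting graph, put
$$w=-\langle\nu,Z+2\tau E\rangle=v(a+2\tau-\partial_eU_j),\qquad \phi=-\log w+2v .$$
For large $j$ we have $w\ge\tau$ on this set, and $w(0)\le4A\tau$.

Consider a maximum point of $\phi-B\rho$. Comparison with the origin gives, at that point,
$$B(\rho-1)\le2A+\log4A,\qquad w\le4Ae^{B+2A}\tau. \tag{11}$$
So $\rho<2$ there if $B$ is large. Over $\partial\Omega_j$ we have $w\ge a-p_0\cdot e-o(1)$, so for small $\tau$ the point does not lie over $\partial\Omega_j$. It is therefore an interior maximum. By (4),
$$L\phi=|\nabla\log w|_F^2+(2v-1)\mathcal S+o(1)\ge c|\nabla\phi|_F^2-o(1).$$
At the maximum, $\nabla\phi=B\nabla\rho$ and $L\phi\le BL\rho\le C_\ell B\mathcal T$. Hence $|\nabla\rho|_F^2\le C_\ell\mathcal T/B$. By Lemma 5(a),
$$|\nabla_i\rho|\le C_\ell B^{-1/2}\quad\text{whenever }\kappa_i\le0 .$$

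Put $\tilde Z=Z+2(\tau-w)E$. By (3), the critical point equation reads
$$wB\,\nabla_i\rho=\kappa_i\langle e_i,\tilde Z\rangle.$$
So $\langle e_i,\tilde Z\rangle\nabla_i\rho\ge0$ whenever $\kappa_i>0$. Summing over all $i$ gives
$$\sum_i\langle e_i,\tilde Z\rangle\nabla_i\rho\ge-C_\ell B^{-1/2}.$$
The vector $\sum\langle e_i,\tilde Z\rangle e_i=\tilde Z+(2v-1)w\,\nu$ differs from $Z$ by $O(w)$. Therefore
$$2(t-1)=\partial_Z\rho\ge-C_\ell\big(B^{-1/2}+w\big).$$
By (11), taking $B$ large and then $\tau$ small gives $t\ge\frac12$. Since $\rho\le2$, letting $j\to\infty$ proves the Claim.

*Half-space case.* Let $\mathbf n$ be the inner normal. If $e\cdot\mathbf n<0$, then (10) with $\ell$ and $R$ large puts $y$ outside $\overline\Omega_\infty$. So the assumption $a>p_0\cdot e$ fails, and $(DU-p_0)\cdot e\le0$ for all such $e$. Hence $DU\in p_0+\mathbb R\mathbf n$, which suffices because $k\ge2$.

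*Entire case.* The function $U$ is 1-Lipschitz, and $s\mapsto U(y_0+se)-as$ is nonincreasing. So (10) gives
$$U(y_0+Re/2)-U(y_0)\ge R\big(a/2-2\sqrt{2/\ell}\big).$$
Letting $R\to\infty$ and then $\ell\to\infty$, we get $U(Re)/R\to a$. Since $e$ was arbitrary,
$$U(Ry)/R\to\Theta(y):=\sup\{p\cdot y:p\in DU(\mathbb R^n)\}$$
locally uniformly.

Suppose the affine hull of $DU(\mathbb R^n)$ has dimension at least $k$. Then its convex hull contains a $k$-dimensional ball. So $\Theta(y)\ge p_1\cdot y+c|\pi y|$, where $|p_1|<1$, $c>0$, and $\pi$ is an orthogonal projection of rank $k$.

For small $\gamma,r>0$, the function
$$\Theta_0(y)=p_1\cdot y+|\pi y|^2-\gamma|y-\pi y|^2$$
is admissible on $\overline B_r$. It equals $\Theta$ at $0$ and is strictly smaller elsewhere in $\overline B_r$. Fix $R$ large. For all large $j$, the function $U_j(R\,\cdot)/R-\Theta_0$ has an interior minimum in $B_r$. At that point ellipticity gives
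$$f\big(\kappa[U_j(R\,\cdot)/R]\big)\ge\min_{\overline B_r}f(\kappa[\Theta_0])>0.$$
The left side tends to zero, a contradiction. This completes Step 2.

### Step 3. The contradiction

By Step 2, all tangent spaces of the graph of $U$ contain a fixed subspace of dimension $n-k+1$. Let $Z_\alpha$ be an orthonormal basis of this spacelike subspace. On the graphs of $U_j$, the functions $\langle\nu,Z_\alpha\rangle$ tend to zero uniformly over bounded sets.

At $y=0$ we have $H=1$, $\kappa_k\ge\delta$ and $f\to0$. A limit of $\kappa(0)$ thus lies on $\partial\Gamma$ and has at least $k$ positive entries, so it has a negative entry. Along a subsequence, $\kappa_n(0)\le-\beta$ for a fixed $\beta>0$.

The function $Q=\log H+Nv$ is maximal at $0$. We compare it with a second test function, in which $H$ is replaced by $\lambda_n=H-\kappa_n$. For a new constant $B$, let $y_j$ maximize
$$G=\log\lambda_n+Nv+B\sum_\alpha\langle\nu,Z_\alpha\rangle^2-|y|^2$$
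over $\overline\Omega_j\cap\{|y|\le n\}$. Since $G(y_j)\ge G(0)\ge Q(0)+\log(1+\beta)$,
$$\log n\ge\log\frac{\lambda_n}H(y_j)\ge\log(1+\beta)+|y_j|^2+\big(Q(0)-Q(y_j)\big)-o(1).$$
So for large $j$ we have, at $y_j$,
$$|y_j|<n,\qquad \kappa_n\le-\tfrac\beta2H,\qquad c\le H\le C. \tag{12}$$
Here and below $c$ and $C$ are independent of $B$. Since $H\to0$ on $\partial\Omega_j$, the point $y_j$ is interior.

Extend $e_n$ from this point by parallel transport along radial geodesics. The function $\tilde\lambda=H-h(e_n,e_n)$ satisfies $\tilde\lambda\le\lambda_n$, with equality at $y_j$. So $G$ still has a local maximum at $y_j$ when $\lambda_n$ is replaced by $\tilde\lambda$.

Summing (4) over $a<n$ and using concavity of $F$ gives $L\tilde\lambda\ge-o(1)$. The critical point equation gives $|\nabla\log\tilde\lambda|\le C+o(1)$, because $h$ is bounded and $\langle\nu,Z_\alpha\rangle\to0$. By (3) and (4), for large $j$,
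$$0\ge LG\ge2B\sum_if_i\kappa_i^2\theta_i-C\mathcal T,\qquad\theta_i=\sum_\alpha\langle e_i,Z_\alpha\rangle^2 .$$
The $Z_\alpha$ are asymptotically tangent, so $0\le\theta_i\le1+o(1)$ and $\sum\theta_i=n-k+1+o(1)$. Hence any $k$ of the $\theta_i$ have sum at least $1-o(1)$. By (12) and Lemma 5(c),
$$0\ge(cB-C)\mathcal T.$$
This is false for large $B$, and Theorem 2(a) is proved. ∎

## 5. Proof of Theorem 2(b)

Let $d$ be the distance to $\partial\Omega$, and let $\mathbf n=Dd$. For a symmetric matrix $B$ and $|p|<1$, call $(B,p)$ *admissible* if the eigenvalues of $B$ with respect to $g_p=I-p\otimes p$ lie in $\Gamma$. Write $f(B;p)$ for $f$ of those eigenvalues. Let $\Gamma'=\Gamma_{k-1}\subset\mathbb R^{n-1}$.

**Lemma 7.** *Let $\zeta\ne0$. The pair $(B+K\zeta\otimes\zeta,p)$ is admissible for some $K$, and then for all larger $K$, if and only if the eigenvalues of $B|_{\zeta^\perp}$ with respect to $g_p|_{\zeta^\perp}$ lie in $\Gamma'$. In that case $f(B+K\zeta\otimes\zeta;p)\to\infty$ as $K\to\infty$, uniformly on compact sets of such triples $(B,p,\zeta)$.*

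*Proof.* In both cases $\kappa\in\Gamma$ implies $(\kappa|1)\in\Gamma'$. So necessity follows from Cauchy interlacing.

Conversely, as $K\to\infty$, one eigenvalue tends to $+\infty$ and the others converge to those of the restriction. For $\mu$ in a compact subset of $\Gamma'$, the explicit form of $P$ shows that $(R,\mu)\in\Gamma$ for large $R$ and that $P(R,\mu)\to\infty$. Uniformity follows from monotonicity in $K$ and a finite covering. ∎

The next lemma replaces the convexity of $\Omega$.

**Lemma 8.** *Given $C_1,r_0>0$, there are controlled constants $c,C>0$ and $r\in(0,r_0)$ with the following property. For each $x_0\in\partial\Omega$ there is a function $\Phi$ on $\overline\Omega\cap\overline B_r(x_0)$ with*
$$\Phi(x_0)=0,\qquad\Phi\le-c|x-x_0|^2,\qquad|D\Phi|\le C,\qquad L\Phi\ge c\mathcal T+C_1|\nabla\Phi| .$$

*Proof.* Let $(\underline B,\underline p)$ be admissible, let $|p|<1$, and put $\zeta=p-\underline p$. The key observation is that **$g_p$ and $g_{\underline p}$ agree on $\zeta^\perp$.** By Lemma 7, applied first at $\underline p$ and then at $p$, the pair $(\underline B+K\zeta\otimes\zeta,p)$ is admissible for large $K$. This is trivially true if $\zeta=0$.

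Put $z=u-\underline u\ge0$. By openness and compactness, there are controlled $K,c_0>0$ such that, with
$$B=D^2\underline u+K\,Dz\otimes Dz-c_0I,$$
the pair $(B,Du)$ stays in a fixed compact set of admissible pairs.

In the coordinates $x$, (3) gives $L\chi=\mathsf a\cdot D^2\chi+O(|D\chi|)$ for any function $\chi$. Here $\mathsf a=\sum f_i\bar e_i\otimes\bar e_i$, and $\bar e_i$ is the projection of $e_i$ to $\mathbb R^n$. The trace of $\mathsf a$ is comparable to $\mathcal T$, and $\mathsf a\cdot D^2u=\psi/v$. By concavity and homogeneity, $\mathsf a\cdot B'\ge f(B';Du)$ whenever $(B',Du)$ is admissible.

Define
$$\Phi=\frac{e^{-Kz}-1}K-\varepsilon\big(d+|x-x_0|^2\big)+\frac N2d^2,\qquad r\le\varepsilon/N .$$
Then $\Phi\le-\varepsilon|x-x_0|^2$, and $|D\Phi|\le C$ independently of $N$. The Hessian of the first term is $e^{-Kz}(B+c_0I-D^2u)$, and $e^{-Kz}\ge c$. Hence
$$L\Phi\ge f\big(e^{-Kz}B+N\,Dd\otimes Dd;\,Du\big)+(c-C\varepsilon)\mathcal T-C.$$
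Fix $\varepsilon$ small. Then fix $N$ large, using Lemma 7, and finally fix $r$ small. ∎

**Lemma 9.** *Let $x_0\in\partial\Omega$ and $V=\alpha(x)\cdot Du+\alpha_0(x)$, where $\alpha$ and $\alpha_0$ are bounded in $C^2(\overline\Omega\cap B_{r_0}(x_0))$. If $V\ge0$ on $\partial\Omega\cap B_{r_0}(x_0)$ and $V(x_0)=0$, then $\partial_{\mathbf n}V(x_0)\ge-C$.*

*Proof.* Let $\epsilon_s$ be the $s$th coordinate vector, so that $u_s=\langle\nu,\epsilon_s\rangle/v$. Put $\hat L=L+2\sum f_i(\nabla_i\log v)\nabla_i$. By (3) and (4),
$$\nabla_iu_s=\kappa_i\langle e_i,\partial_sX\rangle/v,\qquad \hat Lu_s=O(1).$$
Thus $|\hat LV|\le C\sum f_i(1+|\kappa_i|)$ for every function of the stated form.

Choose smooth orthonormal fields $\tau_1,\dots,\tau_{n-1}$ near $x_0$ that are tangent to $\partial\Omega$. Put
$$T_\beta=\tau_\beta\cdot D(u-\varphi),\qquad W=V-\sum T_\beta^2.$$
Then $W=V$ on $\partial\Omega$, and $DW(x_0)=DV(x_0)$.

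Let $\theta_i$ be the squared length of the projection of $e_i$ onto the span of the vectors $dX(\tau_\beta)$. Then $\sum_\beta(\nabla_iT_\beta)^2\ge c\,\theta_i\kappa_i^2-C$. Since $\sum(1-\theta_i)=1$, we have $\theta_i\ge\frac12$ for all $i$ except possibly one index $i_0$. With $\Sigma=\sum_{i\ne i_0}f_i\kappa_i^2$, we obtain
$$LW\le C\mathcal T+C\sum f_i|\kappa_i|\,(1+|\nabla_iW|)-c\Sigma .$$
By Lemma 5(d), $f_i|\kappa_i|\le C(1+\sqrt{f_i\Sigma})$ for every $i$. So Cauchy's inequality gives
$$LW\le C_1\big(\mathcal T+|\nabla W|+|\nabla W|_F^2\big).$$
Hence the bounded function $\tilde W=1-e^{-C_1W}$ satisfies $L\tilde W\le C\mathcal T+C_1|\nabla\tilde W|$.

Take $\Phi$ from Lemma 8 and let $R$ be large. Then $R\Phi-\tilde W\le0$ on the boundary of $\Omega\cap B_r(x_0)$. At any interior critical point of this function, $L(R\Phi-\tilde W)\ge(Rc-C)\mathcal T>0$. So $R\Phi\le\tilde W$ throughout, with equality at $x_0$. Differentiating in the direction $\mathbf n$ proves the lemma. ∎

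**Tangential and mixed derivatives.** On $T\partial\Omega$ we have
$$D^2u=D^2\varphi+\partial_{\mathbf n}(u-\varphi)\,D^2d. \tag{13}$$
This bounds the tangential second derivatives. Lemma 9 with $V=\pm T_\beta$ bounds the mixed ones. Then $H>0$ gives $u_{\mathbf{nn}}\ge-C$.

**The double normal derivative.** The functions $u$ and $\underline u$ induce the same metric $g'=I-d\varphi\otimes d\varphi$ on $\partial\Omega$. For a function $\chi$, let $B_\chi$ be the matrix of $D^2\chi|_{T\partial\Omega}$ in a smooth local $g'$-orthonormal frame. By Lemma 7, the eigenvalues of $B_u$ lie in $\Gamma'$. So do those of $B_{\underline u}-c_1I$, for a controlled $c_1>0$.

Let $G=\sigma_{k-1}^{1/(k-1)}$, and let $m_0=\min_{\partial\Omega}G(B_u)$ be attained at $x_0$. We claim that $m_0\ge c$. We may assume $m_0\le c_1/2$.

Let $t=\operatorname{tr}G'(B_u(x_0))\ge G(I)\ge1$, and put $\mathsf N=G'(B_u(x_0))/t$. This matrix is positive definite and has trace one. Concavity and homogeneity give, on $\partial\Omega$ near $x_0$,
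$$\mathsf N\cdot B_u\ge m_0/t=\mathsf N\cdot B_u(x_0),\qquad \mathsf N\cdot B_{\underline u}\ge c_1 .$$
Put $\gamma=-\mathsf N\cdot B_d$. By (13) for $u$ and for $\underline u$, we get $\gamma\,\partial_{\mathbf n}(u-\underline u)\ge c_1/2$ at $x_0$. Since $0\le\partial_{\mathbf n}(u-\underline u)\le2$, it follows that $\gamma(x_0)\ge c_1/4$.

Extend the frame smoothly and apply Lemma 9 to
$$V=\mathsf N\cdot B_\varphi-\gamma\,Dd\cdot D(u-\varphi)-m_0/t .$$
This gives $u_{\mathbf{nn}}(x_0)\le C$. Since $f\ge1/A$, the pair $(D^2u,Du)(x_0)$ lies in a controlled compact set of admissible pairs. Lemma 7 and continuity now give $m_0\ge c$.

Thus the eigenvalues of $B_u$ stay in a controlled compact subset of $\Gamma'$ on all of $\partial\Omega$. At any boundary point, apply Lemma 7 with $\zeta=\mathbf n$ and the bounded matrix $B=D^2u-u_{\mathbf{nn}}\,\mathbf n\otimes\mathbf n$. Since $f\le A$, we obtain $u_{\mathbf{nn}}\le C$. ∎

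## 6. Proof of Theorem 1

A solution is itself a subsolution, so only existence and uniqueness need proof. Replace $\psi$ by $\psi^{1/\deg P}$, so that the equation reads $f(\kappa[u])=\psi(x,u)$.

**Comparison.** Let $u$ be an admissible solution and $\underline u$ an admissible subsolution with the same boundary values. Suppose $\underline u-u$ has a positive maximum. At any maximum point the gradients agree, so nearby all convex combinations of $u$ and $\underline u$ are admissible. Also $\psi(x,\underline u)\ge\psi(x,u)$ nearby. So $\underline u-u$ is locally a subsolution of a linear elliptic equation with no zero-order term. By the strong maximum principle the set of maximum points is open, which contradicts the boundary condition. Hence $\underline u\le u$, and uniqueness follows.

**Smoothing.** Choose $\underline u_j\in C^\infty(\overline\Omega)$ with $\underline u_j=\varphi$ on $\partial\Omega$ and $\underline u_j\to\underline u$ in $C^2(\overline\Omega)$. To do this, approximate $\underline u$ by smooth functions and subtract an extension of the boundary error, which is small in $C^2$. For large $j$, the function $\underline u_j$ is an admissible subsolution for the right side $(1-\varepsilon_j)\psi$, for some $\varepsilon_j\to0$. For $0\le t\le1$ consider
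$$f(\kappa[u])=\psi_t:=t(1-\varepsilon_j)\psi(x,u)+(1-t)f(\kappa[\underline u_j])(x),\qquad u|_{\partial\Omega}=\varphi. \tag{14}$$
The function $\underline u_j$ is a subsolution for every $t$, and a solution for $t=0$.

**First-order bounds.** Any spacelike solution satisfies $|u|\le\max|\varphi|+\operatorname{diam}\Omega$.

We use the following theorem of Bartnik and Simon [BS]. If boundary data on a bounded smooth domain have a smooth spacelike extension, then they have a spacelike extension $\overline u\in C^2(\overline\Omega)$ with zero mean curvature.

Since $H[u]>0$, comparison gives $\underline u_j\le u\le\overline u$. This bounds $v$ on $\partial\Omega$. In the interior, (3) together with $|\nabla u|^2=v^2-1$ and $|\nabla\psi_t|\le Cv$ gives
$$L_0\log v\ge-Cv,\qquad L_0u=\psi_tv.$$
So $L_0(\log v+Bu)>0$ for large $B$, and $v$ is bounded on $\overline\Omega$. This is the argument of [Ba, GJ1].

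**Conclusion.** Theorem 2 now bounds $D^2u$ uniformly in $t$. So (14) is uniformly elliptic along these solutions, and it is concave in $D^2u$. The Evans–Krylov estimates up to the boundary and Schauder theory bound all higher derivatives. The linearized Dirichlet problem is invertible because $\psi_z\ge0$. The continuity method therefore gives a smooth admissible solution $u_j$ at $t=1$.

At $t=1$ all the estimates are uniform in $j$. Indeed, they involve $\underline u_j$ only through a compact set of admissible pairs containing the values of $(D^2\underline u_j,D\underline u_j)$. A subsequence of $u_j$ converges smoothly to the required solution. ∎

## 7. Proof of Theorem 3

We repeat Section 4 with the Euclidean signs. Now $\nabla_{ij}X=-h_{ij}\nu$, and (4) holds with $\mathcal S$ replaced by $-\mathcal S$. The support function $\chi=\langle X,\nu\rangle$ satisfies
$$\nabla_i\chi=\kappa_i\langle X,e_i\rangle,\qquad L\chi=-\mathcal S\chi+O(1).$$

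*Step 1.* Take $Q=\log H-N\chi$. The coefficient $1+N$ of $\mathcal S$ becomes $N\chi-1\ge N/A-1$, so $N$, $\varepsilon$ and $\delta$ can be fixed as before.

Rotate the maximum point onto the ray through $-E$. By uniform star-shapedness, $M$ is then a uniformly Lipschitz graph in a ball of fixed size about that point, with $\nu=(Du,-1)/\sqrt{1+|Du|^2}$. So the blow-up limit $U$ is entire and Lipschitz.

*Step 2.* Take
$$w=-\langle\nu,Z+2\tau E\rangle=\frac{a+2\tau-\partial_eU_j}{\sqrt{1+|DU_j|^2}},\qquad\phi=-\log w,\qquad\tilde Z=Z+2\tau E.$$
Then $w\ge c\tau$, $w(0)\le C\tau$, and $L\phi=|\nabla\phi|_F^2+\mathcal S+o(1)$. The critical point equation is unchanged. The tangential part $\tilde Z+w\nu$ of $\tilde Z$ again differs from $Z$ by $O(w)$. The rest of Step 2 applies, with constants depending on the Lipschitz bound.

*Step 3.* Replace $Nv$ by $-N\chi$, where $\chi$ is still the support function of the unscaled hypersurface. On the rescaled graphs $|\nabla\chi|\le C$ and $|L\chi|\le C\mathcal T$. The changed signs contribute only $-\mathcal S-2B\mathcal S\sum_\alpha\langle\nu,Z_\alpha\rangle^2$, which is at least $-C\mathcal T$ for large $j$. We reach the same contradiction. ∎
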